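\documentclass{amsart}
\usepackage{amsmath,amssymb,esint}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\Lc}{\mathcal L}
\newcommand{\Nc}{\mathcal N}
\newcommand{\eps}{\varepsilon}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\Cp}{\operatorname{Cap}}

\begin{document}

\title[A criterion for differentiability]{A Wiener-type criterion for differentiability and the Painlev\'e problem for the fractional $p$-Laplacian}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a necessary and sufficient condition for the existence of the gradient of solutions to the fractional $p$-Laplace equation with nonnegative measure data $\mu$, where $p\ge2$ and $\gamma=sp-p+1>0$. At $\mu$-almost every point, the solution is differentiable if and only if the densities $\mu(B_r(x))/r^{n-\gamma}$ are square integrable with respect to $dr/r$. The Riesz potential in the known gradient estimates is the integral of their first power. We also show that a compact set is removable for Lipschitz solutions if and only if its Bessel capacity $C_{2\gamma/3,3/2}$ vanishes. For $p=2$ this is a theorem of Jaye, Nazarov, Reguera and Tolsa, of which we obtain a new proof that uses no singular integral theory.
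\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Aim and scope}
This paper identifies the potential that decides whether a solution of a degenerate nonlocal equation has a gradient at the points where its data are concentrated. We consider
\begin{equation}\label{eq:main}
\Lc u=\mu\quad\text{in }\Omega\subset\R^n,
\end{equation}
where $\mu$ is a nonnegative Radon measure and $\Lc$ is the fractional $p$-Laplacian
\[
\Lc u(x)=\mathrm{P.V.}\int_{\R^n}\frac{\Phi(u(x)-u(y))}{|x-y|^{n+sp}}\,dy,\qquad \Phi(t)=|t|^{p-2}t .
\]
Throughout the paper we assume that $n\ge2$, $p\ge2$, $s\in(0,1)$ and $sp>p-1$. We write
\[
\gamma:=sp-p+1\in(0,1),\qquad d:=n-\gamma,\qquad \theta_\mu(x,r):=\frac{\mu(B_r(x))}{r^{d}} .
\]

\subsubsection{Potential estimates for solutions and their gradients}
For the solution itself, nonlinear potential theory is two-sided. Kilpel\"ainen and Mal\'y \cite{KM} proved that a $p$-superharmonic function is finite at a point exactly when the Wolff potential of its Riesz measure is finite there. The nonlocal counterpart is due to Kuusi, Mingione and Sire \cite{KMS}.

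Upper bounds for the gradient in terms of potentials were found for local equations in \cite{Min,DM,KuMi} and for linear nonlocal equations in \cite{KNS}. Diening, Kim, Lee and Nowak \cite{DKLN} obtained them for nonlinear nonlocal equations of quadratic growth and asked about the case of $p$-growth. For the fractional $p$-Laplacian with $p>2$, Li and Zhang \cite{LZ1,LZ2} recently showed that $|\nabla u(x)|^{p-1}$ is bounded, up to a term of lower order, by the Riesz potential
\[
I^\mu_\gamma(x,R)=\int_0^R\theta_\mu(x,r)\,\frac{dr}{r},
\]
and that $x$ is a Lebesgue point of $\nabla u$ when this potential is finite.

\subsubsection{The converse problem}
These gradient bounds are one-sided. They add up the contributions of all scales in absolute value, and so they ignore cancellation. If $p=2$, then $\nabla u$ is a singular integral of $\mu$, and the cancellation can be studied by harmonic analysis. For $p>2$ there is no kernel, and the ellipticity degenerates with the gradient. We show that the cancellation survives, and that the exact replacement for the Riesz potential is the \emph{square potential}
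\[
S^\mu(x,R):=\Big(\int_0^R\theta_\mu(x,r)^2\,\frac{dr}{r}\Big)^{1/2}.
\]
The terms used in the following statement are made precise in Section \ref{sec:setting}.

\begin{theorem}[Criterion for differentiability]\label{thm:A}
Let $u$ be a weak solution of \eqref{eq:main} with $\mu\ge0$. For $\mu$-almost every $x\in\Omega$ the following are equivalent:
\begin{enumerate}
\item[(i)] $S^\mu(x,R)<\infty$ for some $R>0$;
\item[(ii)] $x$ is a lower Lipschitz point of $u$;
\item[(iii)] $u$ is differentiable at $x$.
\end{enumerate}
\end{theorem}

The condition involves $s$ and $p$ only through $\gamma$. In particular, the exponent $2$ does not depend on $p$.

\subsection{Setting and further main results}\label{sec:setting}
Let $L^{p-1}_{sp}(\R^n)$ be the space of functions with $\int|u|^{p-1}(1+|y|)^{-n-sp}\,dy<\infty$. For $h\ne0$ put $\delta_hu(x)=u(x+h)-u(x)$, $D_hu=\delta_hu/|h|$ and
\begin{equation}\label{eq:weak}
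\langle\Lc u,\varphi\rangle:=\frac12\iint\Phi(D_hu)\,\delta_h\varphi\,\frac{dh\,dx}{|h|^{n+\gamma}} .
\end{equation}
A function $u\in W^{s,p}_\loc(\Omega)\cap L^{p-1}_{sp}(\R^n)$ is a \emph{weak solution} of \eqref{eq:main} if $\langle\Lc u,\varphi\rangle=\int\varphi\,d\mu$ for all $\varphi\in C_c^\infty(\Omega)$. The weak solutions with $\mu\ge0$ are exactly the weak supersolutions. We always take their lower semicontinuous representative $u(x)=\operatorname{ess\,liminf}_{y\to x}u(y)$.

\begin{definition}
Let $u(x)<\infty$. We call $x$ a \emph{lower Lipschitz point} of $u$ if $\liminf_{y\to x}(u(y)-u(x))/|y-x|>-\infty$. We call $u$ \emph{differentiable} at $x$ if for some $\xi\in\R^n$ the quotient
\[
\frac{u(y)-u(x)-\xi\cdot(y-x)}{|y-x|}
\]
has lower limit $0$ and approximate limit $0$ as $y\to x$.
\end{definition}

The approximate limit is needed because a supersolution may be unbounded in every ball. For Lipschitz functions this is the classical notion of differentiability.

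\begin{remark}
Let $\mu$ be the uniform measure on a corner Cantor set whose $k$-th generation consists of $2^{nk}$ cubes of side $l_k$, where $2^{-nk}l_k^{-d}=k^{-a}$ for large $k$ and $a\ge0$. On its support, $I_\gamma^\mu$ is comparable to $\sum k^{-a}$ and $(S^\mu)^2$ is comparable to $\sum k^{-2a}$. If $1/2<a\le1$, the Riesz potential is infinite on the whole support, and yet every solution is differentiable $\mu$-almost everywhere. If $a\le1/2$, every solution is non-differentiable $\mu$-almost everywhere.

The exceptional null set in Theorem \ref{thm:A} cannot be omitted. The supersolution $u=-|x|$ has $\mu=c|x|^{-\gamma}dx$, and at the origin it satisfies (ii) but neither (i) nor (iii).
\end{remark}

Let $\Cp$ denote the Bessel capacity $C_{2\gamma/3,\,3/2}$, see \cite{AH}. Its Wolff potential is $(S^\mu)^2$.

\begin{theorem}[Size of the singular set]\label{thm:B}
Let $u$ be a weak supersolution in $\Omega$. Outside a set of zero capacity $\Cp$, every point of $\Omega$ is a lower Lipschitz point of $u$.
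\end{theorem}

A compact set $K$ is called \emph{removable} if the following holds for every open set $\Omega$: each $u\in C^{0,1}_\loc(\Omega)\cap L^{p-1}_{sp}(\R^n)$ that solves $\Lc u=0$ in $\Omega\setminus K$ solves $\Lc u=0$ in $\Omega$. Describing these sets is the Painlev\'e problem for $\Lc$ in the Lipschitz class.

\begin{theorem}[Painlev\'e problem]\label{thm:C}
A compact set $K\subset\R^n$ is removable if and only if $\Cp(K)=0$.
\end{theorem}

In particular, compact sets of $\sigma$-finite $\mathcal H^d$ measure are removable, while those of dimension larger than $d$ are not \cite[Section 5.1]{AH}. The proofs also give the following endpoint regularity.

\begin{corollary}\label{cor:D}
Let $u$ be a locally Lipschitz weak solution of \eqref{eq:main} with $\mu\ge0$. Then $\nabla u\in W^{\gamma/(p+1),\,p+1}_\loc(\Omega)$, and $u$ is classically differentiable $\mu$-almost everywhere. Moreover, $\int_KS^{\mu|_K}(x,1)^2\,d\mu<\infty$ for every compact $K\subset\Omega$.
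\end{corollary}

\subsection{Related results}
For $p=2$, Theorem \ref{thm:C} was proved by Jaye, Nazarov, Reguera and Tolsa \cite{JNRT}, building on the work of Eiderman, Nazarov and Volberg \cite{ENV} and of Prat \cite{Pr}. The link between Riesz transforms of non-integer dimension and Wolff potentials was discovered by Mateu, Prat and Verdera \cite{MPV}. Lebesgue points of the gradient of a linear Riesz potential, and the capacity of the exceptional set, are studied in \cite{CPV}. These works rely on the representation of $\nabla u$ as a singular integral, and we do not use them.

For $p>2$, Theorems \ref{thm:A}--\ref{thm:C} appear to be new. The Riesz potential estimates give only the sufficient condition $I^\mu_\gamma<\infty$, which is stronger than (i). Removable singularities in classes of lower regularity are treated in \cite{KL}. The $C^{1,\alpha}$ regularity of homogeneous solutions was established by Giovagnoli, Jesus and Silvestre \cite{GJS}; see \cite{Zh,LOS} for other ranges of the parameters.

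\subsection{Approach}
The proofs have three steps.

\textbf{Step 1:} \emph{A cubic estimate for the obstacle problem.} We solve the periodic obstacle problem for $\Lc v+A$ with a Lipschitz obstacle, and let $A$ vary. The function $-\partial_Av$ is nonnegative and solves the linearized equation. We pair it with Bernstein's inequality for $|\nabla v|^2$. The dissipation in that inequality is nonlocal, so it sees all scales at once. By a one-dimensional Hardy inequality it dominates, pointwise, the first variation of a cubic Besov energy. Integrating in $A$ bounds this energy, and hence the integral of the squared potential $S^2$.

Varying the measure and applying a maximum principle to the squared gradient is a key idea of \cite{ENV}. The pairing is an instance of the adjoint method of Evans \cite{Ev}. For the nonlocal Bernstein technique see \cite{CDV}, and for the use of obstacle problems in removability questions see \cite{KZ}.

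\textbf{Step 2:} \emph{Cancellation.} Where the slope of a Lipschitz solution is not small, its increments from one scale to the next are bounded by the densities of the data. The proof is an improvement of flatness, as in \cite{LZ2,Zh}. Translation invariance, through the stress-energy tensor, then shows that the slopes behave like a martingale with respect to the data. We obtain maximal inequalities from Bellman functions in the manner of Burkholder \cite{Bu}.

\textbf{Step 3:} \emph{Lipschitz barriers.} Given a measure with bounded square potential, we damp it where the slope of the solution approaches a threshold. This fixed point problem has a Lipschitz solution, and Step 2 shows that a fixed fraction of the mass remains. The resulting function proves non-removability, and it touches any supersolution from below at a point of the given set.

\subsection{Some open questions}
We do not treat the singular range $1<p<2$, nor the non-homogeneous nonlinearities of \cite{DKLN}. We also do not know whether Theorem \ref{thm:B} holds with differentiability in place of the lower Lipschitz property. Our constants are not uniform as $s\to1$. This is to be expected, since the local analogue of Theorem \ref{thm:C} fails for pieces of hyperplanes.

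\subsection{Outline}
Section \ref{sec:2} collects notation and known results. Step 1 is carried out in Section \ref{sec:3}, and Step 2 in Sections \ref{sec:4} and \ref{sec:5}. Section \ref{sec:6} contains Step 3 and the proofs of the main results.

\section{Preliminaries}\label{sec:2}

\subsection{Some notation}
Constants $c$ depend on $n,s,p$ and on the parameters fixed in the statement at hand. We write $\hat h=h/|h|$ and $\Psi(t)=|t|^p/p$. We fix a smooth radial mollifier $\rho\ge0$, supported in $B_1$ and positive on $\overline B_{1/2}$, and set $\rho_r=r^{-n}\rho(\cdot/r)$.

Periodic means $\Z^n$-periodic, $\T=\R^n/\Z^n$, and $\|\cdot\|_q$ is the norm of $L^q(\T)$. For periodic $u$ and $\varphi$, the $x$-integral in \eqref{eq:weak} is taken over $\T$.

Since $0<\gamma<1$, the pairing \eqref{eq:weak} is defined for globally Lipschitz $u$. It vanishes for affine $u$, and it is continuous under locally uniform convergence of equi-Lipschitz functions. The rescaling $u(x_0+r\,\cdot)/r$ preserves Lipschitz constants and the densities $\theta$ of the data.

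\subsection{Known regularity results}
We use the following four facts.

\textbf{(F1)} Weak supersolutions are locally bounded below and have the representative described above \cite{KKP}. They satisfy the weak Harnack inequality \cite{DKP,Co}: there is $t>0$ such that, if $u\ge0$ in $B_R(x)\Subset\Omega$ and $r\le R/16$, then
\[
\Big(\fint_{B_r(x)}u^t\Big)^{1/t}\le c\inf_{B_r(x)}u+c\Big(r^{sp}\int_{\R^n\setminus B_R(x)}\frac{u_-(y)^{p-1}}{|y-x|^{n+sp}}\,dy\Big)^{\frac1{p-1}} .
\]
Apply this to $u-\inf_{B_R(x)}u$, and let first $r\to0$ and then $R\to0$. It follows that $u$ is approximately continuous wherever it is finite. Moreover, if $u\ge0$ in $\R^n$ and $u(x)=0$, then $u$ vanishes near $x$.

\textbf{(F2)} Weak solutions of $\Lc u=f\in L^\infty_\loc$ are locally Lipschitz \cite[Theorem 1.1]{BT}.

\textbf{(F3)} If $\Lc u=0$ in $B_2$, then for some $\alpha>0$ the norm $\|u\|_{C^{1,\alpha}(B_1)}$ is at most a constant times $\|u\|_{L^\infty(B_2)}+(\int_{|y|>2}|u|^{p-1}|y|^{-n-sp})^{1/(p-1)}$ \cite[Theorem 1.1]{GJS}. By scaling, every globally Lipschitz solution in $\R^n$ is affine.

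\textbf{(F4)} Let $L_a$ be the linear operator with kernel $a(\hat h)|h|^{-n-1-\gamma}$, where $a$ is even, $0\le a\le c_0$ and $\inf_{|e|=1}\int_{S^{n-1}}|e\cdot\omega|^{1+\gamma}a(\omega)\,d\omega\ge1/c_0$. Then
\[
\|w\|_{C^{1,\gamma}(B_{1/2})}\le c\big(\|w\|_{L^1(\R^n)}+\|L_aw\|_{L^\infty(B_1)}\big).
\]
With $L^\infty(\R^n)$ in place of $L^1(\R^n)$, this is \cite[Theorem 1.1]{RS}. The stated form follows in the usual way. One mollifies $w$ and applies that theorem to $w\mathbf 1_{B_r(x)}$ for $B_r(x)\subset B_1$, using $a\le c_0$ to bound the contribution of the exterior. Then one interpolates the $L^\infty$ norm between $C^{1,\gamma}$ and $L^1$, and absorbs.

\subsection{Wolff energy}
The \emph{energy} of a measure $\lambda\ge0$ is $\int S^\lambda(x,1)^2\,d\lambda$. By Wolff's inequality \cite[Section 4.5]{AH}, a compact set has positive capacity if and only if it carries a nonzero measure of finite energy. Such measures do not charge sets of zero capacity. After restricting $\lambda$ to a compact set on which $S^\lambda(\cdot,1)$ is bounded, we may also assume that $\theta_\lambda$ is bounded.

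We call a periodic measure $\lambda\ge0$ \emph{admissible} if $\theta_\lambda(x,r)$ is bounded for $r\le1$ and $\int_\T S^\lambda(x,1)^2\,d\lambda<\infty$. For $q\in\{2,3\}$, Fubini's theorem gives
\begin{equation}\label{eq:fub}
c^{-1}\!\int_\T\theta_\lambda(x,r/2)^{q-1}d\lambda\le r^{-\gamma}\|\theta_\lambda(\cdot,r)\|_q^q\le c\int_\T\theta_\lambda(x,2r)^{q-1}d\lambda .
\end{equation}
Hence the energy condition is equivalent to $\int_0^1r^{-\gamma}\|\theta_\lambda(\cdot,r)\|_3^3\,\frac{dr}r<\infty$.

\subsection{A comparison lemma}
From now on $R=1/10$ and $B=B_{4R}$, so that $\overline B\subset(-\frac12,\frac12)^n$. For $u,v\in W^{s,p}(B)\cap L^{p-1}_{sp}(\R^n)$ we set
\[
\Sigma(x,y)=\Phi(u(x)-u(y))-\Phi(v(x)-v(y)),\qquad \mathcal T(x)=\int_{\R^n\setminus B}\frac{\Sigma(x,y)}{|x-y|^{n+sp}}\,dy .
\]
If $x\in B_{3R}$, $0\le u(x)\le v(x)$ and $v\le H$ in $\R^n$, then
\begin{equation}\label{eq:tail}
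\mathcal T(x)\le cH^{p-1}+c\int_{\R^n\setminus B}\frac{|u(y)|^{p-1}}{|y|^{n+sp}}\,dy .
\end{equation}

\begin{lemma}\label{lem:comp}
\textup{(a)} If $\varphi=(v-u)_+\mathbf 1_B$ vanishes outside $B_{3R}$, then $\langle\Lc u-\Lc v,\varphi\rangle\le\int\mathcal T\varphi\,dx$.

\textup{(b)} Suppose that $v\le u$ in $B$, that $v$ is continuous in $B$, and that $u$ is lower semicontinuous in $B$ and approximately continuous wherever it is finite. If $\Lc u$ and $\Lc v$ are Radon measures in an open set $U\subset B_{3R}$, then $\Lc u\le\Lc v+\mathcal T\,dx$ on $Z=\{u=v\}\cap U$.
\end{lemma}

\begin{proof}
For (a), note that $\Sigma(x,y)(\varphi(x)-\varphi(y))\le0$ on $B\times B$. The remaining pairs contribute $\int\mathcal T\varphi$.

For (b), let $0\le\zeta\in C_c^\infty(U)$ and $\varphi_\eps=\zeta\,(1-(u-v)/\eps)_+$. The mollifications of $\varphi_\eps$ are bounded. They converge to $\zeta$ on $Z$ and to $0$ on the open set $\{u-v>\eps\}$. Since the sets $\{0<u-v\le\eps\}$ decrease to the empty set, we obtain
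\[
\langle\Lc u-\Lc v,\varphi_\eps\rangle\to\int_Z\zeta\,d(\Lc u-\Lc v)\qquad\text{as }\eps\to0 .
\]
On $B\times B$, monotonicity gives $\Sigma(x,y)(\varphi_\eps(x)-\varphi_\eps(y))\le|\Sigma(x,y)||\zeta(x)-\zeta(y)|$, and the right-hand side is integrable against $|x-y|^{-n-sp}$. The left-hand side converges to $\Sigma(x,y)((\zeta\mathbf 1_Z)(x)-(\zeta\mathbf 1_Z)(y))\le0$. By Fatou's lemma, the contribution of $B\times B$ has a nonpositive upper limit. The remaining contribution tends to $\int_Z\zeta\mathcal T\,dx$.
\end{proof}

\section{A cubic estimate for the obstacle problem}\label{sec:3}
Put $G(a,b)=(a^2+b^2)^{(p-2)/2}|a-b|^3$ and, for periodic $v$,
\[
\mathcal G_\eps(v)=\int_\T\int_{|h|>\eps}G\big(D_hv(x-h),D_hv(x)\big)\,\frac{dh\,dx}{|h|^{n+\gamma}} .
\]

\begin{proposition}\label{prop:obst}
Let $\psi$ be periodic and $L$-Lipschitz, and let $A>0$. There are a periodic $L$-Lipschitz function $v\ge\psi$ and a periodic measure $\nu\ge0$, carried by $\{v=\psi\}$, such that
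\[
\Lc v=\nu-A,\qquad \|v-\psi\|_1\le cL^p/A,\qquad \mathcal G_0(v)\le cL^2A .
\]
In particular, $v\to\psi$ uniformly as $A\to\infty$.
\end{proposition}

\begin{proof}
\emph{Step 1: Regularization.} Let $\beta$ be smooth and nondecreasing, with $\beta(t)=0$ for $t\le0$ and $\beta(t)\ge t-1$. Set $\psi_\eps=\rho_\eps*\psi$, $\beta_\eps(t)=\beta(t/\eps)$ and
\[
\Phi_\eps(t)=(t^2+\eps^2)^{\frac{p-2}2}t,\qquad j_\eps(h)=|h|^{1-n}\max\{|h|,\eps\}^{-1-\gamma}.
\]
Note that $j_\eps\in L^1(\R^n)$ and $\Phi_\eps'(t)\ge|t|^{p-2}$. For $a\ge a_0:=-\eps\max\psi_\eps$ we consider on $\T$ the equation
\begin{equation}\label{eq:pen}
-\eps\Delta v+\eps v-\int\Phi_\eps(D_hv)\,j_\eps\,dh+a=\beta_\eps(\psi_\eps-v).
\end{equation}
The integral term is of first order, so $C^{2,1/2}$ solutions are smooth. With $\beta'=\beta_\eps'(\psi_\eps-v)\ge0$, the linearized operator is
\[
\mathcal Mz=-\eps\Delta z+(\eps+\beta')z-\int\Phi_\eps'(D_hv)\,D_hz\,j_\eps\,dh .
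\]
It is symmetric in $L^2(\T)$, because $D_{-h}v(x+h)=-D_hv(x)$. Evaluating at a minimum shows that $\mathcal Mz\ge0$ implies $z\ge0$. By the Fredholm alternative, $\mathcal M\colon C^{2,1/2}(\T)\to C^{0,1/2}(\T)$ is invertible.

Differentiating \eqref{eq:pen} gives $\mathcal M\nabla v=\beta'\nabla\psi_\eps$. Therefore
\[
\mathcal M|\nabla v|^2=2\beta'\nabla v\cdot\nabla\psi_\eps-(\eps+\beta')|\nabla v|^2-2\eps|\nabla^2v|^2-\Gamma,
\]
where
\[
\Gamma(x)=\int\Phi_\eps'(D_hv(x))\,\frac{|\delta_h\nabla v(x)|^2}{|h|}\,j_\eps(h)\,dh .
\]
Since $|\nabla\psi_\eps|\le L$, it follows that
\begin{equation}\label{eq:bern}
\mathcal M(L^2-|\nabla v|^2)\ge\Gamma\ge0 .
\end{equation}
In particular $|\nabla v|\le L$. Evaluating \eqref{eq:pen} at extrema gives $-a/\eps\le v\le\max\psi_\eps$. For $a=a_0$, the constant $\max\psi_\eps$ is a solution. The method of continuity, with the standard estimates for $\Delta$, now yields a $C^1$ curve $a\mapsto v_a\in C^{2,1/2}(\T)$ of solutions for $a\ge a_0$.

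The function $z=-\partial_av_a$ solves $\mathcal Mz=1$, so $z\ge0$. By \eqref{eq:bern} and the symmetry of $\mathcal M$,
\begin{equation}\label{eq:adj}
\int_\T z\,\Gamma\,dx\le\int_\T(L^2-|\nabla v|^2)\,\mathcal Mz\,dx\le L^2 .
\end{equation}

\emph{Step 2: The first variation of $\mathcal G_\eps$.} Let $G_1(a,b)=(|a|+|b|)^{p-2}|a-b|^2$. Then $|\nabla G|\le cG_1$, and $G_1(a,b)$ is comparable to $\big||a|^{(p-2)/2}a-|b|^{(p-2)/2}b\big|^2$. Since $|D_hz(x)|\le(z(x)+z(x+h))/|h|$, translating in $x$ gives
\begin{equation}\label{eq:var}
\frac{d}{da}\mathcal G_\eps(v_a)\le c\int_\T z(x)\int_{|h|>\eps}\sum_{i=-1}^1G_1\big(D_hv(x+ih-h),D_hv(x+ih)\big)\frac{dh\,dx}{|h|^{n+1+\gamma}} .
\end{equation}
We claim that the inner integral is at most $c\,\Gamma(x)$.

Fix $x$ and a unit vector $\omega$. Let $q(t)=D_{t\omega}v(x)$ and $q_0=\omega\cdot\nabla v(x)$, and set
\[
J_\omega(t)=\int_{q_0}^{q(t)}\Phi_\eps'(\tau)(\tau-q_0)\,d\tau\ \ge\ c^{-1}G_1(q(t),q_0).
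\]
We have $tq'=\omega\cdot\delta_{t\omega}\nabla v(x)-(q-q_0)$. Hence
\[
tJ_\omega'=\Phi_\eps'(q)(q-q_0)\big[\omega\cdot\delta_{t\omega}\nabla v(x)-(q-q_0)\big]\le\tfrac14\Phi_\eps'(q)|\delta_{t\omega}\nabla v(x)|^2 .
\]
Since $J_\omega(0)=0$, Fubini's theorem gives
\begin{equation}\label{eq:hardy}
\int_{S^{n-1}}\int_\eps^\infty J_\omega(t)\,\frac{dt\,d\omega}{t^{2+\gamma}}\le c\,\Gamma(x).
\end{equation}
Now let $h=t\omega$. In \eqref{eq:var}, the term $i=0$ equals $G_1(-D_{-h}v(x),D_hv(x))$. The terms $i=\pm1$ are comparable to $G_1(D_{\pm h}v(x),D_{\pm2h}v(x))$, because
\begin{equation}\label{eq:mid}
D_{2h}v(x)=\tfrac12\big(D_hv(x)+D_hv(x+h)\big).
\end{equation}
So the sum in \eqref{eq:var} is at most $c\sum_\pm(J_{\pm\omega}(t)+J_{\pm\omega}(2t))$, and the claim follows from \eqref{eq:hardy}. As $v_{a_0}$ is constant, \eqref{eq:adj} and \eqref{eq:var} give $\mathcal G_\eps(v_A)\le cL^2(A-a_0)$.

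\emph{Step 3: The limit $\eps\to0$.} Integrating \eqref{eq:pen} gives $\int_\T\beta_\eps(\psi_\eps-v_A)\le A+o(1)$, and hence $\|(\psi_\eps-v_A)_+\|_1\to0$. Along a subsequence, $v_A$ converges uniformly to an $L$-Lipschitz function $v\ge\psi$. Moreover, $\beta_\eps(\psi_\eps-v_A)\,dx$ converges weakly to a measure $\nu$ carried by $\{v=\psi\}$. Dominated convergence gives $\Lc v=\nu-A$, and Fatou's lemma gives the bound for $\mathcal G_0(v)$. Finally, testing with $v-\psi$ yields $A\|v-\psi\|_1=-\langle\Lc v,v-\psi\rangle\le cL^p$.
\end{proof}

\begin{lemma}\label{lem:adm}
In Proposition \ref{prop:obst}, the measure $\nu$ is admissible and $\nabla v\in W^{\gamma/(p+1),\,p+1}(\T)$. Moreover, for $(\nu+dx)$-almost every $x$,
\begin{equation}\label{eq:vmo}
\lim_{r\to0}\fint_{B_r(x)}|\nabla v(y)-(\rho_r*\nabla v)(x)|\,dy=0 .
\end{equation}
\end{lemma}

\begin{proof}
Constants may depend on $L$ and $A$. Testing with a cutoff function gives $\nu(B_r(x))\le cr^d$ for $r\le1$.

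Let $\kappa(h)=\|\delta_h\Phi(D_hv)\|_3$ and $\bar\kappa(h)=\sum_{j\ge0}\kappa(2^{-j}h)$. For $|a|,|b|\le L$ we have $|\Phi(a)-\Phi(b)|^3\le cG(a,b)$. Hence $\kappa\in L^3(|h|^{-n-\gamma}dh)$, and by Minkowski's inequality the same holds for $\bar\kappa$.

Put $\omega=\hat h$ and $F_\omega=\Phi(\partial_\omega v)$. By \eqref{eq:mid}, $\Phi(D_{2h}v)$ lies between $\Phi(D_hv)$ and $\Phi(D_hv)(\cdot+h)$. Bisecting the segment $[x,x+h]$ repeatedly towards either endpoint, we obtain
\[
\|\Phi(D_hv)-F_\omega\|_3\le\bar\kappa(h),\qquad \|\Phi(D_hv)-F_\omega(\cdot+h)\|_3\le\bar\kappa(h).
\]
In particular $\|\delta_hF_\omega\|_3\le2\bar\kappa(h)$. The kernel $\partial_\omega\rho_r$ has integral zero on every line parallel to $\omega$, so $\|\partial_\omega\rho_r*F_\omega\|_3\le cr^{-2}\int_0^r\bar\kappa(t\omega)\,dt$. For $|h|\le r$ this gives
\[
\|\rho_r*\delta_{-h}\Phi(D_hv)\|_3\le c\frac{|h|}{r}\Big(\bar\kappa(h)+\frac1r\int_0^r\bar\kappa(t\omega)\,dt\Big).
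\]
For $|h|>r$ the same norm is at most $\kappa(h)$. Since $\rho_r*\Lc v=\frac12\int\rho_r*\delta_{-h}\Phi(D_hv)\,|h|^{-n-\gamma}dh$, we conclude that
\[
r^\gamma\|\rho_r*\Lc v\|_3\le c\int\bar\kappa(h)\min\Big\{\Big(\frac{|h|}r\Big)^{1-\gamma},\Big(\frac r{|h|}\Big)^{\gamma}\Big\}\frac{dh}{|h|^n}.
\]
Multiply by $r^{-\gamma/3}$ and apply Young's convolution inequality with respect to $dr/r$. This shows that $r^{2\gamma/3}\|\rho_r*\Lc v\|_3$ belongs to $L^3(dr/r)$. As $\theta_\nu(\cdot,r/2)\le cr^\gamma(\rho_r*\Lc v+A)$, the measure $\nu$ is admissible.

Next, $G(a,b)\ge c^{-1}|a-b|^{p+1}$. The characterization of Besov spaces by second differences \cite{Tr} therefore gives $\nabla v\in W^{\gamma/(p+1),p+1}(\T)$. This means that $\mathcal D(y)=\int_{|h|<1}|\delta_h\nabla v(y)|^{p+1}|h|^{-n-\gamma}dh$ is integrable. The average in \eqref{eq:vmo} is at most $c(r^{-d}\int_{B_r(x)}\mathcal D)^{1/(p+1)}$. Since $d<n$, this tends to zero for $\mathcal H^d$-almost every $x$. The growth bound gives $\nu+dx\ll\mathcal H^d$.
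\end{proof}

\section{Excess estimates}\label{sec:4}
In this section $v$ is periodic and $1$-Lipschitz, and $g=\Lc v$ is a signed measure with $|g|\le\lambda$. Here $\lambda$ is a periodic measure with bounded densities $\theta_\lambda(x,r)$, $r\le1$. Except in Lemma \ref{lem:norms}, the constants do not depend on $v$ or $\lambda$.

\subsection{Slopes, excess and densities}
For $k\in\Z$ let $r_k=2^{-k}r_0$, $v_k=\rho_{r_k}*v$ and $m_k=\nabla v_k$. By periodicity, $|m_k|\le\min\{1,c/r_k\}$. We fix $r_0=r_0(n)\ge\sqrt n$ so large that $|m_0|\le1/8$. With $\ell_{k,x}(y)=v_k(x)+m_k(x)\cdot(y-x)$, define
\[
e_k(x)=\frac1{r_k}\Big(\fint_{B_{r_k}(x)}|v-\ell_{k,x}|^2\Big)^{1/2},\qquad E_k=\sum_{j\le k}2^{-\gamma(k-j)}e_j .
\]
The map $v\mapsto\ell_{k,x}$ is a bounded projection of $L^2(B_{r_k}(x))$ onto the affine functions. Hence $E_k\le c$, and $E_k$ is comparable to $E_{k+1}$. For $|y-x|\le8r_k$ we have
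\begin{equation}\label{eq:slopes}
|m_k(y)-m_k(x)|+|m_k(x)-m_{k-1}(x)|+r_k|\nabla m_k(x)|\le cE_k(x).
\end{equation}
Splitting into dyadic annuli gives
\begin{equation}\label{eq:Etail}
r_k^\gamma\int_{|y-x|>r_k}\frac{|v(y)-\ell_{k,x}(y)|}{|y-x|^{n+1+\gamma}}\,dy\le cE_k(x).
\end{equation}

We measure the data by
\[
\Theta_k(x)=\Big(r_k^{-d-1}\int_{B_{r_k}(x)}\int_{B_{r_k}(x)}\frac{d\lambda(y)\,d\lambda(z)}{|y-z|^{d-1}}\Big)^{1/2}\ge c^{-1}\theta_\lambda(x,r_k).
\]
Up to normalization, this is the norm of $\lambda|_{B_{r_k}(x)}$ in the dual of $\dot H^{(1+\gamma)/2}(\R^n)$. It is monotone and subadditive in $\lambda$, and it equals $cr_k^\gamma$ for Lebesgue measure. By periodicity, $\Theta_j(y)\le c(j)\Theta_0(x)$ for $j\le0$ and all $x,y$. For $k\ge0$ and $\alpha\in(\gamma/2,\gamma)$, set
\[
\Theta^\alpha_k=\sum_{j=0}^k2^{-\alpha(k-j)}\Theta_j .
\]
Then $\Theta_k^\alpha$ is comparable to $\Theta^\alpha_{k+1}$, and $\Theta_k^\alpha(y)\le c\Theta_k^\alpha(x)$ for $|x-y|\le8r_k$. We abbreviate
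\[
\alpha_0=\tfrac78\gamma,\qquad P_k=\Theta_k^{\alpha_0},\qquad Q_k=\sum_{j\ge k}P_j .
\]
Note that $P_j/r_j\le P_k/r_k$ for $0\le j\le k$.

\begin{lemma}\label{lem:norms}
Let $\lambda$ be admissible, $\alpha\in(\gamma/2,\gamma)$ and $Z_k=\sum_{j\ge k}\Theta_j^\alpha$. Then the quantities
\[
\sup_{k\ge0}\|\Theta_k^\alpha\|_\infty,\qquad\Big(\sum_{k\ge0}r_k^{-\gamma}\|Z_k\|_3^3\Big)^{1/3},\qquad\sup_{k\ge0}r_k^{-\gamma/2}\|Z_k\|_2
\]
are finite, and $r_k^{-\gamma/2}\|Z_k\|_2\to0$. If $\lambda$ is replaced by $\eps\rho_r*\lambda$, the three quantities are at most $c(\lambda)\eps$, uniformly in $r$.
\end{lemma}

\begin{proof}
Decomposing the kernel dyadically gives
\[
\Theta_k(x)^2\le c\sum_{j\ge k}2^{-(1-\gamma)(j-k)}\fint_{B_{2r_k}(x)}\theta_\lambda(y,3r_j)^2\,dy .
\]
This bounds the first quantity. For $q\in\{2,3\}$ it also gives $\|\Theta_k\|_q\le c\sum_{j\ge k}\|\theta_\lambda(\cdot,r_j)\|_q$. Put $t_{j,q}=r_j^{-\gamma/q}\|\theta_\lambda(\cdot,r_j)\|_q$. Since $\alpha>\gamma/q$, there is $\tau>0$ with
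\[
r_k^{-\gamma/q}\|Z_k\|_q\le c\sum_{j\ge0}2^{-\tau|j-k|}t_{j,q}.
\]
By \eqref{eq:fub}, $(t_{j,3})_j\in\ell^3$. By \eqref{eq:fub} and H\"older's inequality, $t_{j,2}\to0$. Mollification does not increase the norms of $\theta_\lambda(\cdot,r_j)$, which gives the last assertion.
\end{proof}

\subsection{Excess decay}

\begin{lemma}\label{lem:decay}
For $\eta\in(0,1)$ there are $N_1\in\mathbb N$, $\eps_1>0$ and $c$ with the following property. If $|m_k(x)|\ge\eta$ and $E_k(x)\le\eps_1$, then
\[
E_{k+N_1}(x)\le2^{-\alpha_0N_1}E_k(x)+c\,\Theta_k(x).
\]
\end{lemma}

\begin{proof}
Periodicity plays no role here, so we rescale to $x=0$, $k=0$ and $r_k=1$. Fix $N_1$, to be chosen below, and suppose that the claim fails for all $\eps_1$ and $c$. Since $E_{N_1}\le c(N_1)E_0$, we find $1$-Lipschitz functions $v^i$ with the following properties. Their excesses $\tau_i=E_0>0$ tend to $0$, their data satisfy $\Theta_0/\tau_i\to0$, their slopes $\xi_i=m_0$ tend to some $\xi$ with $|\xi|\ge\eta$, and $E_{N_1}>2^{-\alpha_0N_1}\tau_i$.

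Let $\ell^i$ be the affine function $\ell_{0,0}$ associated with $v^i$, and let $w_i=(v^i-\ell^i)/\tau_i$. By \eqref{eq:Etail},
\begin{equation}\label{eq:wi}
\|w_i\|_{L^2(B_1)}+\int_{|y|>1}|w_i||y|^{-n-1-\gamma}\,dy\le c .
\end{equation}
Since $\Lc\ell^i=0$, every Lipschitz function $\varphi$ supported in $B_1$ satisfies
\[
\Big|\iint a_i\,\delta_hw_i\,\delta_h\varphi\,\frac{dh\,dx}{|h|^{n+1+\gamma}}\Big|\le o(1)\,[\varphi]_{\dot H^{(1+\gamma)/2}},\qquad a_i=\int_0^1\Phi'(\xi_i\cdot\hat h+t\tau_iD_hw_i)\,dt .
\]
The coefficient $a_i$ is symmetric in the pair $(x,x+h)$, and $c^{-1}|\xi_i\cdot\hat h|^{p-2}\le a_i\le c$. Moreover $a_i\to a:=\Phi'(\xi\cdot\hat h)$ pointwise, because $\tau_iw_i\to0$ locally uniformly.

Take $\varphi=\zeta^2w_i$, where $\zeta$ is a cutoff function for $B_{1/2}$ in $B_{3/4}$. We use the identity
\[
\delta_hw\,\delta_h(\zeta^2w)=|\delta_h(\zeta w)|^2-w(x)w(x+h)|\delta_h\zeta|^2 .
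\]
The last term is controlled by \eqref{eq:wi}. By Plancherel's theorem, the kernel $|\xi_i\cdot\hat h|^{p-2}|h|^{-n-1-\gamma}$ is coercive on $\dot H^{(1+\gamma)/2}$. Hence $\zeta w_i$ is bounded in $H^{(1+\gamma)/2}$. A subsequence of $w_i$ converges to some $w$, weakly in $H^{(1+\gamma)/2}(B_{1/2})$ and strongly in $L^2(B_{1/2})$.

For $\varphi\in C_c^\infty(B_{1/4})$, the values of $w_i$ outside $B_{1/2}$ contribute at most $c\|\varphi\|_{L^1}$, by \eqref{eq:wi}. All other terms pass to the limit. Thus $|L_a(w\mathbf 1_{B_{1/2}})|\le c$ in $B_{1/4}$, and (F4) gives $\|w\|_{C^{1,\gamma}(B_{1/8})}\le c$.

It follows that $\limsup_ie_j/\tau_i\le c2^{-\gamma j}$ for each $j\ge1$, where $e_j$ refers to $v^i$. Therefore $\limsup_iE_{N_1}/\tau_i\le cN_12^{-\gamma N_1}$, with $c$ independent of $N_1$. As $\alpha_0<\gamma$, this is a contradiction for large $N_1$.
\end{proof}

\begin{lemma}\label{lem:flat}
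For $\eps>0$ there are $N_2\in\mathbb N$ and $\eps_2>0$ such that $E_k(x)>\eps$ implies $\Theta_{k-N_2}(x)>\eps_2$.
\end{lemma}

\begin{proof}
Otherwise, after rescaling, we find $1$-Lipschitz functions $v^i$ with $v^i(0)=0$, $E_0(0)>\eps$ and $|\Lc v^i|(B_{2^i})\to0$. A subsequence converges locally uniformly to a Lipschitz solution in $\R^n$, which is affine by (F3). Since the $e_j$ are bounded, $E_0(0)\to0$. This is a contradiction.
\end{proof}

The next estimate is linear in the data and requires no smallness assumption.

\begin{proposition}\label{prop:excess}
Let $\eta\in(0,1)$ and $k\ge0$. If $|m_k(x)|\ge\eta$, then $E_k(x)\le cP_k(x)$.
\end{proposition}

\begin{proof}
Take $N_1$ and $\eps_1$ from Lemma \ref{lem:decay} with $\eta/2$ in place of $\eta$, and let $\eps\le\eps_1$. All quantities are evaluated at $x$. Let $i\le k$ be the largest integer such that $E_i>\eps$ or $|m_i|<\eta/2$. Since $|m_j|\le c/r_j$, it exists and $i\ge-c$. Iterating Lemma \ref{lem:decay} gives
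\begin{equation}\label{eq:iter}
E_j\le c2^{-\alpha_0(j-i)}E_i+c\sum_{l=i+1}^j2^{-\alpha_0(j-l)}\Theta_l\qquad(i\le j\le k),
\end{equation}
with $c$ independent of $\eps$. If $E_i\le\eps$, then $|m_i|<\eta/2$, and \eqref{eq:slopes} and \eqref{eq:iter} give
\[
\eta/2\le|m_k-m_i|\le c\eps+c\sum_{l=i+1}^k\Theta_l .
\]
We fix $\eps$ with $c\eps\le\eta/4$, and obtain $E_i\le c\sum_{l=i+1}^k\Theta_l$. If instead $E_i>\eps$, then Lemma \ref{lem:flat} gives $E_i\le c\le c\,\Theta_{i-N_2}$. In both cases \eqref{eq:iter} yields $E_k\le c\sum_{l=i-N_2}^k2^{-\alpha_0(k-l)}\Theta_l$. The boundedly many terms with $l<0$ are controlled by the term $l=0$ of $P_k$.
\end{proof}

For $k\ge1$ and a given $\eta$, let $\Nc_k=\{\max\{|m_{k-1}|,|m_k|\}\ge\eta\}$. Then $E_k\le cP_k$ on $\Nc_k$. If $V$ is Lipschitz and constant on $\{|m|\le\eta\}$, then \eqref{eq:slopes} gives
\begin{equation}\label{eq:V}
|V(m_k)-V(m_{k-1})|+r_k|\nabla(V\circ m_k)|\le c\operatorname{Lip}(V)P_k\qquad\text{a.e.}
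\end{equation}
The bound for the first term holds everywhere.

\begin{corollary}\label{cor:osc}
If $x_0\in\Nc_k$, then $|\nabla v(y)-m_k(x_0)|+E_k(x_0)\le cQ_k(y)$ for almost every $y\in B_{8r_k}(x_0)$.
\end{corollary}

\begin{proof}
We have $E_k(x_0)\le cP_k(x_0)\le cP_k(y)$. Choose $\xi\in\{m_{k-1}(x_0),m_k(x_0)\}$ with $|\xi|\ge\eta$. The function $V(m)=\min\{|m-\xi|,\eta/2\}$ is constant on $\{|m|\le\eta/2\}$. Summing \eqref{eq:V}, with $\eta/2$ in place of $\eta$, and using \eqref{eq:slopes}, we get
\[
V(\nabla v(y))\le V(m_k(y))+cQ_{k+1}(y)\le cQ_k(y).
\]
It remains to note that $|m-\xi|\le cV(m)$ for $|m|\le1$, and that $|\xi-m_k(x_0)|\le cE_k(x_0)$.
\end{proof}

\section{Cancellation at the gradient level}\label{sec:5}
We keep the setting of Section \ref{sec:4} and fix $\eta\in(0,1)$. In addition we assume that
\[
g=\nu-f\,dx,\qquad\nu\ge0,\qquad0\le f\in L^\infty,\qquad\nu+f\,dx\le\lambda,
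\]
and that \eqref{eq:vmo} holds $\lambda$-almost everywhere. We call a periodic function $a\ge0$ \emph{$k$-regular} if $a(x)\le c_*a(y)$ for $|x-y|\le8r_k$. The constants below may depend on $c_*$.

\begin{lemma}\label{lem:stress}
Let $k\ge1$, and let $X$ be a periodic Lipschitz vector field that vanishes outside $\Nc_k$. If $|X|+r_k|\nabla X|\le a$ for a $k$-regular function $a$, then
\[
\limsup_{l\to\infty}\Big|\int_\T X\cdot(m_l-m_k)\,dg\Big|\le c\,r_k^{-\gamma}\int_\T aQ_k^2\,dx .
\]
\end{lemma}

\begin{proof}
Write $r=r_k$. We use a partition of unity at scale $r$, and split the components of $X$ into positive and negative parts. It then suffices to prove
\begin{equation}\label{eq:loc}
\limsup_{l\to\infty}\int\zeta\,e\cdot(m_l-m_k)\,dg\le cr^{-\gamma}\int_{B_{5r}(x_0)}Q_k^2\,dx
\end{equation}
whenever $|e|=1$, $x_0\in\Nc_k$, and $\zeta\ge0$ is supported in $B_r(x_0)$ with $\zeta+r|\nabla\zeta|\le1$.

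Let $\xi=m_k(x_0)$ and $w=v-\ell_{k,x_0}$. For $0<t<r$ put $w^t=t^{-1}\delta_{te}w$. Set
\[
\Sigma_h=\Phi(D_hv)-\Phi(\xi\cdot\hat h),\qquad\Pi_h=\Psi(D_hv)-\Psi(\xi\cdot\hat h)-\Phi(\xi\cdot\hat h)D_hw .
\]
Since $p\ge2$ and $v$ is $1$-Lipschitz, $|\Sigma_h|\le c|D_hw|$ and $0\le\Pi_h\le c|D_hw|^2$. As $\Lc\ell_{k,x_0}=0$,
\[
\int\zeta w^t\,dg=\frac12\iint_{|h|<r}\Sigma_h\,\delta_h(\zeta w^t)\frac{dh\,dx}{|h|^{n+\gamma}}-\int\zeta w^t\int_{|h|>r}\Sigma_h\frac{dh}{|h|^{n+\gamma}}\,dx .
\]
The convexity of $\Psi$ gives $\Sigma_h\,\delta_hw^t\le|h|\,t^{-1}\delta_{te}\Pi_h$. Multiply this by $\zeta\ge0$ and move $\delta_{te}$ onto $\zeta$. The first integral is then at most
\[
\frac12\iint_{|h|<r}\Big(|h|\frac{\delta_{-te}\zeta}{t}\,\Pi_h+\Sigma_h\,\delta_h\zeta\;w^t(x+h)\Big)\frac{dh\,dx}{|h|^{n+\gamma}}\le cr^{-\gamma}\int_{B_{5r}(x_0)}|\nabla w|^2dx .
\]
In the second integral, \eqref{eq:Etail} bounds the integral in $h$ by $cr^{-\gamma}(E_k(x_0)+|w(x)|/r)$. By Young's inequality and Corollary \ref{cor:osc},
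\[
\int\zeta w^t\,dg\le cr^{-\gamma}\int_{B_{5r}(x_0)}\big(|\nabla w|^2+E_k(x_0)^2\big)dx\le cr^{-\gamma}\int_{B_{5r}(x_0)}Q_k^2\,dx .
\]
Now take $t=r_l$. At a point where \eqref{eq:vmo} holds, the Arzel\`a--Ascoli theorem shows that $w^{r_l}-e\cdot(m_l-\xi)\to0$. By dominated convergence, \eqref{eq:loc} holds with $\xi$ in place of $m_k$. By \eqref{eq:slopes}, replacing $\xi$ with $m_k$ costs at most $cE_k(x_0)\lambda(B_r(x_0))\le cr^{n-\gamma}P_k(x_0)^2$. This is bounded by the right-hand side of \eqref{eq:loc}.
\end{proof}

The following proposition plays the role of It\^o's formula.

\begin{proposition}\label{prop:ito}
Let $0\le k_0<k_1$. For $k_0\le k\le k_1$, let $U_k$ be periodic continuous functions and let $W_k$ be $k$-regular. Let $H_k$ be periodic Lipschitz vector fields that vanish where $|m_k|<\eta$, with $H_{k_0}=0$. Assume that, for $k_0<k\le k_1$,
\begin{align}
&U_k-U_{k-1}\le H_{k-1}\cdot(m_k-m_{k-1})+W_k^3P_k^2,\label{eq:I1}\\
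&|H_k-H_{k-1}|+r_k|\nabla H_k|+r_k|\nabla H_{k-1}|\le W_k^3P_k,\label{eq:I2}\\
&|H_k|+|H_{k-1}|+W_k^3P_k\le c_*W_k^2 .\label{eq:I3}
\end{align}
Then
\begin{align*}
\int_\T(U_{k_1}-U_{k_0})\,d\nu&\le c\sum_{k=k_0+1}^{k_1}\Big(r_k^{-\gamma}\|W_kQ_k\|_3^3+\|f\|_\infty\|W_k^2P_k\|_1\Big)\\
&\quad+c\,r_{k_1}^{-\gamma}\|W_{k_1}Q_{k_1}\|_2^2 .
\end{align*}
\end{proposition}

\begin{proof}
Sum \eqref{eq:I1} over $k$ and integrate against $\nu$. By Fubini's theorem and $k$-regularity,
\[
\int_\T W_k^3P_k^2\,d\nu\le cr_k^{-n}\int_\T W_k^3P_k^2\,\nu(B_{r_k}(x))\,dx\le cr_k^{-\gamma}\|W_kP_k\|_3^3 .
\]
In the linear terms we replace $\nu$ by $g$. Since $|m_k-m_{k-1}|\le cP_k$ where $H_{k-1}\ne0$, each replacement costs at most $c\|f\|_\infty\|W_k^2P_k\|_1$. For every $l$, summation by parts gives
\[
\sum_{k=k_0+1}^{k_1}H_{k-1}\cdot(m_k-m_{k-1})=\sum_{k=k_0+1}^{k_1}(H_k-H_{k-1})\cdot(m_l-m_k)-H_{k_1}\cdot(m_l-m_{k_1}).
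\]
Integrate against $g$ and let $l\to\infty$. We apply Lemma \ref{lem:stress} with $a=W_k^3P_k$ to the terms of the sum, and with $a=c_*W_{k_1}^2$ to the last term.
\end{proof}

\begin{corollary}\label{cor:conv}
In Proposition \ref{prop:obst}, $\nu$-almost every point is a Lebesgue point of $\nabla v$. In particular, $v$ is classically differentiable $\nu$-almost everywhere.
\end{corollary}

\begin{proof}
After dividing by $L$ we may assume that $L=1$. By Lemma \ref{lem:adm}, the assumptions of this section hold with the admissible measure $\lambda=\nu+A\,dx$. In view of \eqref{eq:vmo}, we only need to show that $m_k$ converges $\nu$-almost everywhere.

Let $V$ be smooth and zero on $\{|m|\le\eta\}$. Let $\phi\ge1/8$ be smooth and even, with $\phi(t)=t^2$ for $|t|\ge1/2$. Put $F(y,M)=M^2\phi(y/M)$, and note that $\partial_yF$ is Lipschitz in $(y,M)$. For $k\ge k_0\ge1$ and $\tau\in(0,1)$, define
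\begin{gather*}
Y_k=V(m_k)-V(m_{k_0}),\qquad M_k=\max\{\tau,|Y_{k_0}|,\dots,|Y_k|\},\\
U_k=F(Y_k,M_k),\qquad H_k=\partial_yF(Y_k,M_k)\,\nabla V(m_k).
\end{gather*}
We have $F(Y_k,M_k)=F(Y_k,M_{k-1})$, since both sides equal $Y_k^2$ if $M_k>M_{k-1}$. So Taylor's formula gives \eqref{eq:I1} with a constant $W_k$. Here we use that $Y_k=Y_{k-1}$ and $H_{k-1}=0$ outside $\Nc_k$, while $|m_k-m_{k-1}|\le cP_k$ on $\Nc_k$.

By \eqref{eq:V} and the monotonicity of $P_j/r_j$, we have $|\nabla Y_k|+|\nabla M_k|\le cP_k/r_k$. Together with \eqref{eq:V} for $V$ and $\nabla V$, this gives \eqref{eq:I2}. Condition \eqref{eq:I3} holds because $H_k$ and $P_k$ are bounded. Finally $H_{k_0}=0$, because $\phi'(0)=0$.

We have $U_{k_1}\ge M_{k_1}^2/8$ and $U_{k_0}\le c\tau^2$. Let $k_1\to\infty$ and $\tau\to0$ in Proposition \ref{prop:ito}. With Lemma \ref{lem:norms}, this gives
\[
\int_\T\sup_{k\ge k_0}|V(m_k)-V(m_{k_0})|^2\,d\nu\le c\sum_{k>k_0}\big(r_k^{-\gamma}\|Q_k\|_3^3+r_k^{\gamma/3}\big),
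\]
and the right-hand side tends to $0$ as $k_0\to\infty$. Hence $V(m_k)$ converges $\nu$-almost everywhere. Countably many such functions $V$, with $\eta\to0$, separate the points of $\R^n$. As $m_k$ is bounded, it converges $\nu$-almost everywhere.
\end{proof}

\section{Lipschitz barriers and proofs of the main results}\label{sec:6}

\subsection{Construction of barriers}

\begin{proposition}\label{prop:barrier}
Let $\sigma$ be admissible with $\sigma(\T)=1$, and let $\chi\ge0$ be bounded and periodic with $\|\chi\|_1=1$. Then there are a periodic Lipschitz function $v$ and a periodic measure $\nu\ne0$ with $0\le\nu\le\sigma$ such that $\Lc v=\nu-\nu(\T)\chi$.
\end{proposition}

\begin{proof}
Let $\eps\in(0,1)$ be small, $N\ge1$ and $\sigma_N=\eps\rho_{r_N}*\sigma$. Constants may depend on $\sigma$ and $\chi$, but not on $\eps$, $N$ or $k$. For a periodic function $v$ with slopes $m_j$, and for $k\ge0$, put
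\[
b_k[v]=\Big(\tfrac12-\max\big\{\tfrac14,|m_0|,\dots,|m_{\min\{k,N\}}|\big\}\Big)_+ .
\]

\emph{Step 1: A fixed point.} For $b\in C(\T;[0,1])$ let $\nu=b\sigma_N$. Let $\tilde v$ be the periodic solution with mean zero of $\Lc\tilde v=\nu-\nu(\T)\chi$, obtained by minimizing the strictly convex energy. By monotonicity, $\tilde v\in L^1(\T)$ is bounded and depends continuously on $b$. So the map $b\mapsto b_N[\tilde v]$ is continuous, and its image is equi-Lipschitz. By Schauder's theorem it has a fixed point, which we use from now on.

By (F2), $L=\max\{1,\|\nabla\tilde v\|_\infty\}$ is finite. Put $v=\tilde v/L$ and $b_k=b_k[v]\ge b_k[\tilde v]$. Then Section \ref{sec:4} applies to $v$ with
\[
\lambda=b_N\sigma_N+\eps\chi\,dx .
\]
Let $T_k$ be the quantity $\Theta_k^{3\gamma/4}$ formed with $\sigma_N$ instead of $\lambda$. Then $c^{-1}\eps r_k^{3\gamma/4}\le T_k\le c\eps$ by Lemma \ref{lem:norms}.

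\emph{Step 2: The weights vary slowly.} We show by induction on $k$ that, if $\eps$ is small,
\begin{equation}\label{eq:slow}
b_j\ge2^{-\gamma/8}b_{j-1},\qquad b_j(y)\le2b_j(x)\ \text{ for }|x-y|\le8r_j\qquad(1\le j\le k),
\end{equation}
and
\begin{equation}\label{eq:PT}
P_k\le c_1b_kT_k .
\end{equation}
Note that $b_0\equiv1/4$. Assume \eqref{eq:slow}, and let $0\le j\le k$. Then $b_N\le b_j\le2b_j(x)$ in $B_{r_j}(x)$. Moreover $c^{-1}r_j^{\gamma/8}\le b_j\le2^{\gamma(k-j)/8}b_k$. Writing $\Theta_j'$ for the quantity $\Theta_j$ formed with $\sigma_N$, we get
\[
\Theta_j\le2b_j\Theta_j'+c\eps r_j^\gamma\le c\,2^{\gamma(k-j)/8}b_k\big(\Theta'_j+\eps r_j^{7\gamma/8}\big).
\]
Multiply by $2^{-\alpha_0(k-j)}$ and sum over $j$. This gives \eqref{eq:PT}, with $c_1$ independent of $k$.

Next, apply \eqref{eq:V} to $V(m)=\max\{1/4,|m|\}$ and use the monotonicity of $P_j/r_j$. This gives
\begin{equation}\label{eq:bk}
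|b_{k+1}-b_k|+r_{k+1}|\nabla b_{k+1}|\le cP_{k+1}\le cP_k\le c\,c_1\eps\,b_k .
\end{equation}
For small $\eps$, this proves \eqref{eq:slow} for $j=k+1$ and completes the induction.

In particular $b_N>0$, so $|m_k|<1/2$ for $0\le k\le N$. Since $\sigma_N\le c\eps r_N^{-\gamma}dx$, we have $\Theta_j'\le c\eps2^{-\gamma(j-N)}$ for $j\ge N$. Hence $Q_N\le c\sum_{j\ge N}T_j\le c\eps$. Summing \eqref{eq:V} over $k>N$ gives $|\nabla v|\le\frac12+c\eps\le\frac34$. This forces $L=1$. Thus $v=\tilde v$ and $\nu=b_N\sigma_N$, and Section \ref{sec:5} applies with $f=\nu(\T)\chi\le c\eps$.

\emph{Step 3: A lower bound for the mass.} Let $\phi\ge1/2$ be smooth on $(0,\infty)$, equal to $1/t$ for $t\le1$ and constant for $t\ge5/4$. For $0<b\le1/4$ and $0\le k\le N$, set
\[
F(m,b)=\frac1b\,\phi\Big(\frac{1/2-|m|}{b}\Big),\qquad U_k=F(m_k,b_k),\qquad H_k=\nabla_mF(m_k,b_k).
\]
The function $F$ does not depend on $m$ for $|m|\le3/16$. We take $\eta=1/8$, so that $H_k$ vanishes where $|m_k|\le\eta$, and $H_0=0$. Where $1/2-|m|\ge b/2$, the derivatives of $F$ of order $i\le2$ are bounded by $cb^{-1-i}$. By \eqref{eq:slow}, this region contains $[m_{k-1},m_k]\times[b_k,b_{k-1}]$.

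If $b_k<b_{k-1}$, then $1/2-|m_k|=b_k$, and both $F(m_k,b_k)$ and $F(m_k,b_{k-1})$ equal $1/b_k$. So $U_k=F(m_k,b_{k-1})$ in all cases. Outside $\Nc_k$ we have $U_k=U_{k-1}$ and $H_k=H_{k-1}=0$. On $\Nc_k$ we have $|m_k-m_{k-1}|+r_k|\nabla m_k|\le cP_k$. Taylor's formula, \eqref{eq:bk} and \eqref{eq:PT} now give \eqref{eq:I1}--\eqref{eq:I3} with $W_k=c/b_k$.

Since $b_j$ is nonincreasing in $j$, \eqref{eq:PT} gives
\[
W_kQ_k\le c\sum_{j\ge k}T_j,\qquad W_k^2P_k\le cr_k^{-\gamma/8}T_k .
\]
We apply Proposition \ref{prop:ito} with $k_0=0$ and $k_1=N$, and then Lemma \ref{lem:norms}. The result is
\[
\frac\eps2=\int_\T\frac{d\nu}{2b_N}\le\int_\T U_N\,d\nu\le c\nu(\T)+c\eps^3+c\eps^2\sum_{k\ge1}r_k^{\gamma/3-\gamma/8}+c\eps^2 .
\]
Fixing $\eps$ small, we obtain $\nu(\T)\ge\eps/c$ for all $N$.

Finally, let $N\to\infty$. Along a subsequence, the $1$-Lipschitz functions $v$ converge uniformly, and the measures $\nu\le\sigma_N$ converge weakly. The limits have the required properties.
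\end{proof}

\subsection{Proofs of the main results}
The statements about supersolutions are local, and they are invariant under translations and dilations. It therefore suffices to assume $\overline B\subset\Omega$ and to prove them in $B_R$. After adding a constant, we may assume that $u\ge0$ in $\overline B$.

\begin{proof}[Proof of Theorem \ref{thm:B}]
The lower Lipschitz points form a Borel set; see \eqref{eq:FL} below. By capacitability, it is enough to show that every compact set $K\subset B_R$ with $\Cp(K)>0$ contains such a point.

The set $K+\Z^n$ carries an admissible measure $\sigma$ with $\sigma(\T)=1$. Proposition \ref{prop:barrier} with $\chi=1$ gives a Lipschitz function $v$ with $\Lc v=\nu-A$, where $A>0$ and $\nu$ is carried by $K+\Z^n$. We normalize $\max v=0$. Then $v<0$ outside $K+\Z^n$. Indeed, otherwise (F1) applied to $-v$ shows that $v$ vanishes in a ball disjoint from $K+\Z^n$. In that ball we would have $\Lc v\ge0$ and also $\Lc v=-A$.

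Let $\eps>0$ be so small that $v\le-2\eps$ in $\overline B\setminus B_{2R}$. Choose $y\in B_R$ with $v(y)>-\eps$ and $u(y)<\infty$. For large $\Lambda$,
\[
0\le\kappa:=\min_{\overline B}(u-\Lambda v)\le u(y)+\Lambda\eps\le\tfrac32\Lambda\eps .
\]
Hence the minimum is attained on a compact subset of $B_{2R}$.

Suppose that this subset does not meet $K$. For small $\tau>0$, the function $\varphi=(\Lambda v+\kappa+\tau-u)_+\mathbf 1_B$ is then compactly supported in $B_{2R}\setminus K$, and $\int\varphi>0$. Also $\Lambda v+\kappa+\tau\le2\Lambda\eps$ in $\R^n$. Lemma \ref{lem:comp}(a) and \eqref{eq:tail} give
\[
\Lambda^{p-1}A\int\varphi\,dx\le\langle\Lc u-\Lc(\Lambda v),\varphi\rangle\le\big(c(\Lambda\eps)^{p-1}+c(u)\big)\int\varphi\,dx .
\]
This is impossible if we first choose $\eps$ small and then $\Lambda$ large. So the Lipschitz function $\Lambda v+\kappa$ touches $u$ from below at a point of $K$.
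\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}]
Clearly (iii) implies (ii). Suppose that (i) holds and (ii) fails on a set of positive $\mu$-measure. This set contains a compact set $K$ such that $\mu|_K\ne0$ has finite energy. Then $\Cp(K)>0$, which contradicts Theorem \ref{thm:B}.

It remains to show that (ii) implies (i) and (iii) $\mu$-almost everywhere. For $L>0$, let
\begin{equation}\label{eq:FL}
I_L(x)=\min_{y\in\overline B}\big(u(y)+L|x-y|\big),\qquad F_L=\{x\in B_R:u(x)=I_L(x)\}.
\end{equation}
The sets $F_L$ are relatively closed and increase with $L$. Their union is the set of lower Lipschitz points in $B_R$. Fix $L\ge1/R$ so large that $I_L\le LR$ in $B_R$. This is possible because $u$ is finite on a dense set. On the unit cube centered at $0$, define
\[
\psi(x)=\min\big\{I_L(x),\,\max\{-1,L(2R-|x|)\}\big\},
\]
and extend it periodically. Then $\psi$ is $L$-Lipschitz and $\psi\le u$ in $B$. Moreover $\psi=I_L$ in $B_R$, and $\psi=-1$ in $B\setminus B_{3R}$.

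Take $v$ and $\nu$ from Proposition \ref{prop:obst}. We choose $A$ so large that $v\le\psi+1/2$, and that $A$ exceeds the right-hand side of \eqref{eq:tail} for $H=2LR+1$. For $\tau>0$, the function $\varphi=(v-\tau-u)_+\mathbf 1_B$ vanishes outside $B_{3R}$ and is compactly supported in $\{v>\psi\}$. Hence $\langle\Lc u-\Lc v,\varphi\rangle\ge A\int\varphi$, and Lemma \ref{lem:comp}(a) forces $\varphi=0$. Thus $v\le u$ in $B$.

For $x\in B_R$, the minimum in \eqref{eq:FL} is attained in $B_{2R}$. Since $v$ is $L$-Lipschitz, it follows that $v\le I_L$ in $B_R$. So $v=I_L$ in $B_R$, and $u=v$ on $F_L$. Lemma \ref{lem:comp}(b) and the choice of $A$ now give
\begin{equation}\label{eq:munu}
\mu|_{F_L}\le\nu .
\end{equation}

By Lemma \ref{lem:adm}, $\mu|_{F_L}$ has finite energy, so its square potential is finite $\mu$-almost everywhere on $F_L$. By the Besicovitch density theorem, $\mu$-almost every $x\in F_L$ satisfies $\mu(B_r(x))\le2\mu(F_L\cap B_r(x))$ for all small $r$. This proves (i) almost everywhere on $F_L$.

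By \eqref{eq:munu} and Corollary \ref{cor:conv}, $\mu$-almost every $x\in F_{L/2}$ is a Lebesgue point of $\nabla v$. Let $\xi=\nabla v(x)$. For $y\in B_R$ we have $v(y)\ge I_{L/2}(y)\ge v(x)-\frac L2|y-x|$, so $|\xi|\le L/2$. On the other hand, $|\nabla v|=L$ almost everywhere in $B_R\setminus F_L$, because there the minimum in \eqref{eq:FL} is attained at a different point. Hence $F_L$ has Lebesgue density one at $x$. Since $u\ge v$, with equality on $F_L$, and $v$ is classically differentiable at $x$, we obtain (iii). Letting $L\to\infty$ along a sequence completes the proof.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:D}]
If $u$ is Lipschitz in $\overline B$, then $F_L=B_R$ for large $L$. In the previous proof we then have $u=v$ and $\mu\le\nu$ in $B_R$. The assertions follow from Lemma \ref{lem:adm}, Corollary \ref{cor:conv} and a covering argument.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:C}]
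Suppose that $\Cp(K)>0$. After a dilation we may assume $K\subset B_R$. Apply Proposition \ref{prop:barrier} with $\sigma$ carried by $K+\Z^n$ and with $\chi=0$ in $B$. We obtain a bounded Lipschitz function $v$ with $\Lc v=\nu$ in $B$, where $\nu|_B\ne0$ is carried by $K$. So $K$ is not removable.

Now suppose that $\Cp(K)=0$, so that in particular $|K|=0$. Let $u\in C^{0,1}_\loc(\Omega)\cap L^{p-1}_{sp}(\R^n)$ solve $\Lc u=0$ in $\Omega\setminus K$. We may assume $\overline B\subset\Omega$, and it suffices to show that $\Lc u=0$ in $B_R$.

Choose a periodic Lipschitz function $\psi$ that equals $u$ in $B$. For $A\ge1$, let $v_A$ and $\nu_A$ be given by Proposition \ref{prop:obst}. The functions $v_A$ are uniformly bounded, and $v_A\ge u$ in $B$. Apply Lemma \ref{lem:comp}(b) to this pair in $U=B_R\setminus K$. It gives $\Lc v_A\le C\,dx$ on $\{v_A=u\}\cap U$, with $C\ge0$ independent of $A$. On $\{v_A>u\}\cap B_R$ we have $\Lc v_A=-A\,dx$. Finally $\nu_A(K)=0$, because $\nu_A$ is admissible. Therefore $\Lc v_A\le C\,dx$ in all of $B_R$.

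Letting $A\to\infty$, we get $\Lc\psi\le C$ in $B_R$. Since $u=\psi$ in $B$, the difference $\Lc u-\Lc\psi$ is a bounded function in $B_R$. Hence $\Lc u$ is bounded above in $B_R$. The same argument applies to $-u$, so $\Lc u\in L^\infty(B_R)$. This function vanishes outside the null set $K$, and therefore $\Lc u=0$ in $B_R$.
\end{proof}

\end{document}
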